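\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\sX}{\mathsf{X}}
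\newcommand{\sY}{\mathsf{Y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[]{The greatest prime factor of $ab+1$ and a conjecture of S\'ark\"ozy and Stewart}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shifted products, greatest prime factor, dispersion method, determinant equation}

\begin{document}

\begin{abstract}
S\'ark\"ozy and Stewart conjectured that if $\cA,\cB\subset\{1,\dots,N\}$ have positive density, then some number $ab+1$ with $a\in\cA$, $b\in\cB$ has a prime factor $\gg N^2$. We prove this in the sharp form $P^+(ab+1)\ge c|\cA||\cB|$ with $c$ absolute. For sets of density $\delta$ the best previous bound was Fouvry's $N^{1+\delta-o(1)}$. We also show that $ab+1=kp$ is soluble with $p$ prime and $k\ll\delta^{-1-\varepsilon}$. The proof has two parts. The first is a Type-II estimate for moduli as large as $x/(\log x)^{O(1)}$, valid also when both factors are near $x^{1/2}$. The second is an exchange of small prime factors between $a$ and $b$, which makes this estimate applicable to arbitrary sets.
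\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $P^+(n)$ be the greatest prime factor of $n$. For $\cA,\cB\subset\{1,\dots,N\}$ put
$$
\Gamma(\cA,\cB):=\max_{a\in\cA,\ b\in\cB}P^+(ab+1).
$$
In 2000, S\'ark\"ozy and Stewart \cite[Conjecture 1]{SS} proposed the following.
\begin{conjecture*}
For every $\delta>0$ there is $c(\delta)>0$ such that $\Gamma(\cA,\cB)>c(\delta)N^2$ whenever $|\cA|,|\cB|\ge\delta N$ and $N$ is large in terms of $\delta$.
\end{conjecture*}
The large sieve controls the products $ab$ in progressions to moduli up to about $N$, and the difficulty is to find prime factors much beyond this point. Stewart \cite{Stewart} reached $N^{1+(1-\varepsilon)\delta^2}$ for small $\delta$. In 2009, Matom\"aki \cite{Matomaki} obtained $N^{1+\delta/9}$. Fouvry \cite{Fouvry} improved this to $N^{1+\delta-o(1)}$, and proved the conjecture when one of the sets is the whole of $\{1,\dots,N\}$. All these exponents tend to $1$ as $\delta\to0$.

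Two recent developments are relevant. Li \cite{Li} found an arrangement of the dispersion method which takes a convolution of two sequences of length $x^{1/2}$ past the modulus $x^{1/2}$, when the moduli carry bilinear weights. OpenAI \cite{OAI1,OAI2} introduced dilation graphs and determined the distribution of the large prime factors of $p-1$. Results on divisor correlations \cite{Walsh,HLWW} and on multiplicative functions at shifted primes \cite{LWW,Chowla} have followed. These works concern functions which behave predictably under multiplication by small primes, a property that the sets $\cA$ and $\cB$ need not have.

\subsection{Main Results}
We prove the conjecture, with the best possible dependence on the densities.
\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\delta>0$ and $N\ge N_0(\delta)$. If $\cA,\cB\subset\{1,\dots,N\}$ and $|\cA|,|\cB|\ge\delta N$, then
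$$
\Gamma(\cA,\cB)\ge c|\cA||\cB|.
$$
\end{theorem}
For two initial intervals $\Gamma(\cA,\cB)\le|\cA||\cB|+1$, so only the value of $c$ could be improved. Table~\ref{tab} lists the earlier bounds.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ll}
\hline
& Lower bound for $\Gamma(\cA,\cB)$\\
\hline
Stewart \cite{Stewart} & $\min\bigl(N^{1+(1-\varepsilon)\delta^2},\ c_\varepsilon(N/\log N)^{4/3}\bigr)$\\
Matom\"aki \cite{Matomaki} & $N^{1+\delta/9}$\\
Fouvry \cite{Fouvry} & $N^{1+\delta-o(1)}$\\
\hline
Theorem~\ref{thm:main} & $c\delta^2N^2$\\
\hline
\end{tabular}
\medskip
\caption{\small Bounds for two arbitrary sets of fixed density $\delta$}\label{tab}
\end{table}

Theorem~\ref{thm:main} comes from a count of the solutions of $ab+1=kp$.
\begin{theorem}\label{thm:count}
Fix an integer $K\ge1$ and $0<\varepsilon<1$. Let $X,Y\le N$, and let $\alpha,\beta$ be $1$-bounded sequences supported on $[1,X]$ and $[1,Y]$. Then, uniformly as $N\to\infty$,
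$$
\frac1K\sum_{k\le K}k\sum_{ab+1=kp}\alpha_a\beta_b\log p=\sum_{a,b}\alpha_a\beta_b+O_\varepsilon\left(K^{-1+\varepsilon}(XY)^{1/2}\|\alpha\|_2\|\beta\|_2\right)+o(N^2).
$$
\end{theorem}
Taking indicator functions and $X=Y=N$ gives the following.
\begin{corollary}
If $|\cA|,|\cB|\ge\delta N$ and $N\ge N_0(\delta,\varepsilon)$, then for some $k\ll_\varepsilon\delta^{-1-\varepsilon}$ there are $\gg_{\delta,\varepsilon}N^2/\log N$ pairs $(a,b)\in\cA\times\cB$ for which $(ab+1)/k$ is prime.
\end{corollary}
The classes $1$ and $-1$ modulo an integer near $1/\delta$ show that $k\gg\delta^{-1}$ may be necessary. For an individual $k$ there are only local obstructions. Let $\vartheta(n)=\log n$ if $n$ is prime and $\vartheta(n)=0$ otherwise, and put
$$
\Pi(w):=\prod_{p\le w}\left(1-\frac1p\right),\qquad\nu_w(n):=\Pi(w)^{-1}\one_{P^-(n)>w}.
$$
Arithmetic functions are taken to vanish at non-integers.
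\begin{theorem}\label{thm:model}
Let $k\ge1$, $w\ge k+2$ and $N\ge N_0(k,w)$. For all $1$-bounded sequences $\alpha,\beta$,
$$
\sum_{a,b\le N}\alpha_a\beta_b\,(\vartheta-\nu_w)\left(\frac{ab+1}{k}\right)\ll_k w^{-1/4}N^2.
$$
\end{theorem}

\subsection{A Type-II estimate for very large moduli}
Put $L:=\log x$ and $z_0:=\exp(L^{1/2})$. Let $C_0$ be the absolute constant fixed after Lemma~\ref{lem:mean}. We call $s$ \textit{$r$-admissible} if it is square-free and $s=p\sigma$, where $p\ge\sigma^{C_0}$ is prime and $\sigma$ has at least $r$ prime factors, all larger than $L$. For a sequence supported on $m\sim M$ we consider the condition that, for every $A'>0$,
\begin{equation}\label{eq:cancel}
\sum_m\alpha_m\chi(m)m^{i\omega}\ll_{A'}ML^{-A'}\qquad\text{for $|\omega|\le x^3$ and all $\chi$ of modulus at most $L^{A'}$.}
\end{equation}
It is preserved by twisting with a character of modulus $L^{O(1)}$.
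\begin{theorem}[Type-II estimate]\label{thm:II}
For every $A>0$ there is $r_0=r_0(A)$ such that the following holds for all fixed $B,k\ge1$. Let $x^{1/20}\le M,N\le x$ and $S\le L^B$. Let $\alpha_m,\beta_n$ be $1$-bounded and supported on $m\sim M$, $n\sim N$ with $P^-(mn)>z_0$, and suppose that $\alpha$ satisfies \eqref{eq:cancel}. Let $\lambda_s$ be $1$-bounded and supported on $r_0$-admissible $s\sim S$. Then
$$
\sum_{q\ge1}\Biggl|\sum_s\lambda_s\sum_{kmn=qs+1}\alpha_m\beta_n\Biggr|^2\ll MNSL^{-A}.
$$
\end{theorem}
\begin{corollary}\label{cor:primes}
For every $A>0$ there is $r_1=r_1(A)$ such that, for all fixed $B,k\ge1$, all $S\le L^B$ and all $1$-bounded $\lambda_s$ supported on $r_1$-admissible $s\sim S$,
$$
\sum_{q\le x/S}\Biggl|\sum_s\lambda_s\,(\vartheta-\nu_{z_0})\left(\frac{qs+1}{k}\right)\Biggr|^2\ll xSL^{-A}.
$$
\end{corollary}
The nearest relative of Theorem~\ref{thm:II} is the one-sided marked Type-II estimate of \cite{OAI2}. There the prime factors of $s$ exceed $\exp(L^{0.1})$ and carry prescribed weights. We need $\lambda_s$ to be arbitrary and $s$ to be of size $L^{O(1)}$.

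\subsection{Outline of the method}
Li's estimate \cite{Li} rests on two choices. First, Cauchy's inequality strips the large part of the modulus of its coefficient, and this variable is then traded for a short complementary divisor. Second, at the next step two long variables are held outside while \textit{both} copies of the short factor stay inside. It is the second choice that keeps the diagonal acceptable when $M=N$.

Our argument has a similar shape, with a modulus $q$ of size $x/L^{O(1)}$. Eliminating $q$ leaves the equation
$$
k(s_2m_1n_1-s_1m_2n_2)=s_2-s_1,\qquad s_i=p_i\sigma_i,\quad\sigma_i\asymp\Sigma.
$$
Hold the long variables $m_1,n_2$ outside, together with $p_2$. If $\sigma_2$ were outside as well, there would be $O(1)$ solutions on average and nothing could cancel. With $\sigma_1$ and $\sigma_2$ both inside there are about $\Sigma$ solutions, which leaves room for a saving.

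Li treats his off-diagonal terms with sums of Kloosterman sums. This is not possible at our size of $q$, and we bound an operator norm instead. Here we take the framework of \cite{OAI2}, which has precedents in \cite{HR}: the above equation as a graph on primitive vectors, the subtraction of major arcs, the padding by many auxiliary primes, and the modelling of divisibility by random lines. In place of the memory expansion of \cite{OAI2} we use the matrix Chernoff inequality, in the manner of Rudelson's sampling theorem \cite{Rudelson}. The major arcs are handled by the method of Matom\"aki and Radziwi\l\l\ \cite{MR}.

Corollary~\ref{cor:primes} does not apply directly to Theorem~\ref{thm:model}, since $\alpha_{sa}$ does not split into a function of $s$ and a function of $a$. Write $E(n)=(\vartheta-\nu_{z_0})((n+1)/k)$, and let $T$ be the block of the matrix $(E(ab))$ on which the small prime factors of $a$ and $b$ are prescribed. An energy increment, in the spirit of Tao's entropy decrement \cite{Tao}, gives a range of primes such that $TT^*$ hardly depends on those which divide $b$. But $T$ is unchanged when primes are moved between $a$ and $b$ in a way that preserves sizes. An estimate of the kind used by Maier and Tenenbaum \cite{MT} supplies enough such moves. So $TT^*$ hardly depends on the primes dividing $a$ either, and the same is true of $T^*T$. Many blocks then correlate with one pair of test functions, contrary to Corollary~\ref{cor:primes}.

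\subsection{Scope and limitations}
The number $N_0(\delta)$ is ineffective, and we have no explicit rate in Theorem~\ref{thm:count}. The results of \cite{Stewart,Matomaki,Fouvry} for sets of density tending to zero are therefore not superseded. We borrow ideas from \cite{OAI2}, but no theorem of \cite{Li,OAI2} is used.

Theorem~\ref{thm:II} and Corollary~\ref{cor:primes} occupy Sections \ref{sec:disp}--\ref{sec:II}. Theorem~\ref{thm:model} is proved in Section~\ref{sec:model}, and Theorems~\ref{thm:count} and~\ref{thm:main} in Section~\ref{sec:final}.

\subsection*{Notation}
The letter $p$ denotes a prime, $P^-(n)$ is the least prime factor of $n$ (with $P^-(1)=\infty$), and $\sm(n;z)$ is the largest $z$-smooth divisor of $n$. We use $n\sim N$ for $N<n\le2N$, $e(t)$ for $\exp(2\pi it)$, $\tau$ for the divisor function and $c_d(n)$ for the Ramanujan sum. For a matrix or operator, $\|\cdot\|$ is the operator norm. A random $z$-smooth number is \textit{harmonic} if it equals $n$ with probability $\Pi(z)/n$; its exponents at different primes are then independent. In Sections \ref{sec:prelim}--\ref{sec:II} the letters $M,N$ are as in Theorem~\ref{thm:II}, $X:=MN$, and implied constants may depend on $A,B,k$ and the constants in \eqref{eq:cancel}.

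\section{Preliminary Lemmas}\label{sec:prelim}
We use freely the prime number theorem, the Bombieri--Vinogradov theorem, the upper bound sieve, the fundamental lemma and the mean value theorem for Dirichlet polynomials; see \cite{IK}. Shiu's theorem \cite{Shiu} and Rankin's trick give
\begin{align}
\sum_{l\le Y}\tau(sl+i)^2&\ll\tau((s,i))^2\,Y(\log Y)^3&&(0<|i|<s\le Y^{1/2}),\label{eq:shiu}\\
\sum_{n>Y,\ P^+(n)\le z}\frac1n&\ll Y^{-1/\log z}\log z&&(z\ge10).\label{eq:rankin}
\end{align}

\subsection{Dirichlet polynomials}
\begin{lemma}\label{lem:mu}
For $x^{1/20}\le M\le x$, the sequence $\mu(m)\one_{P^-(m)>z_0}\one_{m\sim M}$ satisfies \eqref{eq:cancel}.
\end{lemma}
\begin{proof}
For $\mu$ itself, on ranges of length at least $x^{1/40}$, this is the classical consequence of the Vinogradov--Korobov zero-free region and Siegel's theorem; see \cite[Section 2]{MRT}. Now $\mu\one_{P^->z_0}$ is the convolution of $\mu$ with the indicator of the $z_0$-smooth numbers $d$. Use the classical bound for $d\le M^{1/2}$ and \eqref{eq:rankin} for larger $d$.
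\end{proof}

\begin{lemma}\label{lem:mean}
There is an absolute $c_0\in(0,1)$ with the following property. Let $\alpha,\beta$ be as in Theorem~\ref{thm:II}, let $L^{1/c_0}\le P\le L^B$, $X\le T\le x^3$ and $|\gamma_p|\le1$. Then
$$
\int_{-T}^T\Biggl|\sum_{p\sim P}\sum_{m,n}\gamma_p\alpha_m\beta_n(pmn)^{i\omega}\Biggr|^2d\omega\ll P^{2-2c_0}TXL^3.
$$
\end{lemma}
\begin{proof}
Where $|\sum\gamma_pp^{i\omega}|\le P^{1-c_0}$, apply the mean value theorem to $\alpha*\beta$. Let $\mathcal T$ be a $1$-spaced set of the remaining $\omega$. By \cite[Lemma 8]{MR}, the number of $1$-spaced points of $[-T,T]$ at which $|\sum\gamma_pp^{i\omega}|\ge2P/V$ is
$$
\ll V^2T^{2\log V/\log P}\exp\left(2\frac{\log T\log\log T}{\log P}\right).
$$
Hence $|\mathcal T|\ll x^{13c_0}$. Van der Corput's estimates give $\sum_{n\sim N}n^{i\omega}\ll N/|\omega|+N^{1-c_1}$ for $1\le|\omega|\le2x^3$, with $c_1>0$ absolute. By duality,
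$$
\sum_{\omega\in\mathcal T}\Bigl|\sum_n\beta_nn^{i\omega}\Bigr|^2\ll N\left(NL+|\mathcal T|N^{1-c_1}\right)\ll N^2L
$$
if $c_0\le c_1/260$. By \eqref{eq:cancel} the remaining $\omega$ therefore contribute $O(P^2X^2L^{-A'})$ for every $A'$.
\end{proof}
We fix $C_0:=200/c_0$.

\subsection{Random submatrices}
Let $A_j$ be independent random positive semidefinite matrices of order at most $n$, with $\|A_j\|\le\rho$ always, and put $\mu=\|\sum\E A_j\|$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tropp} states that
$$
\Prob\Bigl(\Bigl\|\sum A_j\Bigr\|\ge v\mu\Bigr)\le n\left(e^{v-1}v^{-v}\right)^{\mu/\rho}\qquad(v\ge1).
$$
Since $e^{v-1}v^{-v}\le e^{2-v}$, the norm exceeds $2\mu+t\rho$ with probability at most $ne^{-t}$. Thus
\begin{equation}\label{eq:chernoff}
\Bigl(\E\Bigl\|\sum A_j\Bigr\|^h\Bigr)^{1/h}\ll\mu+h\rho\qquad(h\ge1+\log n).
\end{equation}

\begin{lemma}\label{lem:sample}
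Let $\sY$ be a matrix with at most $n$ rows and columns, and let $P,d\ge1$. Partition the rows into blocks, and the columns into blocks. In each block, independently, choose a random subset which contains any given index with probability at most $1/P$. Let $\sX$ be the chosen submatrix. Suppose that $|\sY_{ij}|^2\le a_{ij}b_{ij}$ with $0\le b_{ij}\le a_{ij}$, and that
\begin{enumerate}
\item[(i)] $\|\sY\|\ll P$;
\item[(ii)] all row and column sums of $(b_{ij})$ are $O(dP)$;
\item[(iii)] along any row or column, the sum of $a_{ij}$ over the chosen part of any one block is always $O(1)$.
\end{enumerate}
Then $(\E\|\sX\|^{2h})^{1/h}\ll dh^2$ for $h\ge1+\log n$.
\end{lemma}
\begin{proof}
By Cauchy's inequality, the squared norm of a submatrix is at most its largest column sum of $a_{ij}$ times its largest row sum of $b_{ij}$. The same holds with rows and columns interchanged.

Let $\sY'$ consist of the chosen rows and all columns. Then $\sY'^*\sY'$ is a sum of independent positive semidefinite matrices, one for each block of rows. Each has norm $O(dP)$, and the expectation of the sum is at most $\sY^*\sY/P$. By \eqref{eq:chernoff}, $\|\sY'\|^2$ has $L^h$-norm $O(hdP)$.

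Let $\rho$ be the largest column sum of $b_{ij}$ over the chosen rows. Each column sum has mean $O(d)$, and each block contributes $O(1)$ to it. By \eqref{eq:chernoff} for diagonal matrices, $\rho$ has $L^h$-norm $O(d+h)$.

Finally condition on the rows. Then $\sX\sX^*$ is a sum of independent matrices of norm $O(\rho)$, one for each block of columns, and its expectation is at most $\sY'\sY'^*/P$. So the conditional $L^h$-norm of $\|\sX\|^2$ is $O(\|\sY'\|^2/P+h\rho)$, and the lemma follows.
\end{proof}

\subsection{Random divisors}
Let $\tau_{1/2}(g)\in[0,1]$ be the Dirichlet coefficients of $\zeta^{1/2}$. Call a random $y$-smooth number \textit{half-harmonic} if it equals $g$ with probability $\Pi(y)^{1/2}\tau_{1/2}(g)/g$. The product of two independent ones is harmonic.
\begin{lemma}\label{lem:spread}
Let $y\ge10$ and $H\ge1$. Let $g_1,\dots,g_4$ be independent half-harmonic $y$-smooth numbers, and put $f_1=g_1g_2$, $f_2=g_3g_4$. There is an event $\cG$, determined by $f_1f_2$, with $\Prob(\cG)\ge1-1/H$ and
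$$
\E\Bigl[\one_\cG\sum_{j\in\Z}\Prob\bigl(\lfloor\log(g_2/g_3)\rfloor=j\bigm|f_1,f_2\bigr)^2\Bigr]\ll_H\frac1{\log y}.
$$
\end{lemma}
\begin{proof}
Put $f=f_1f_2$. Given $f_1,f_2$, different primes are distributed among the $g_i$ independently, and a prime $p\,\|\,f$ divides $g_2g_3$ with probability $1/2$. The sum over $j$ is at most the probability that two conditionally independent copies of $\log(g_2/g_3)$ differ by at most $1$. Majorizing by the Fej\'er kernel, we find that it is
$$
\ll\int_{-1}^1\prod_{p\,\|\,f}\frac{1+\cos(t\log p)}2\,dt.
$$
The events $p\,\|\,f$ are independent, with probabilities $2/p+O(p^{-2})$. For $1\le j\le\log\log y$ let $\Omega_j$ count the primes $p\,\|\,f$ in $I_j:=(y^{\exp(-j)},y]$. Then $\E(4/5)^{\Omega_j}\ll e^{-2j/5}$, so $\Prob(\Omega_j<8j/5-C)\ll(4/5)^Ce^{-j/25}$. Let $\cG$ be the event that $\Omega_j\ge8j/5-C$ for all $j$, with $C=C(H)$ large.

If $|t|\le1$ and $e^j\le|t|\log y<e^{j+1}$, the prime number theorem gives $\sum_{p\in I_j}\cos(t\log p)/p=O(1)$. The expectation of $\one_\cG$ times the integrand is then at most
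$$
2^{C-8j/5}\,\E\prod_{p\,\|\,f,\ p\in I_j}\bigl(1+\cos(t\log p)\bigr)\ll_H2^{-8j/5}.
$$
Since $2^{8/5}>e$, these ranges contribute $O_H(1/\log y)$ in total. So does the range $|t|\le e/\log y$.
\end{proof}

\section{The dispersion method}\label{sec:disp}
We reduce Theorem~\ref{thm:II} to two sums over a determinant equation. Let $r\ge1$, $P$ and $S\le L^B$ satisfy
\begin{equation}\label{eq:sizes}
L^r\le\Sigma:=2S/P\le P^{2/C_0},\qquad\text{and put}\qquad R:=\Sigma^5.
\end{equation}
In particular $\Sigma^{100}\le P$. Let $\cP_1,\cP_2$ be disjoint sets of primes $p\sim P$. For $i=1,2$ let $\lambda^{(i)}$ be $1$-bounded and supported on numbers $s_i=p_i\sigma_i\sim S$, where $p_i\in\cP_i$ and $\sigma_i$ is a product of exactly $r$ primes larger than $L$. Thus $\Sigma/4<\sigma_i<\Sigma$. Let $(\alpha,\beta)$ and $(\alpha',\beta')$ be two pairs as in Theorem~\ref{thm:II}.

Fix a smooth $\psi:\R\to[0,1]$, supported on $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\fM\subset\R/\Z$ be the set of points within $2R/S$ of a fraction with denominator at most $R$, and let $\fm$ be its complement. Then $|\fM|\le4R^3/S$. With
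$$
t:=s_2m_1n_1-s_1m_2n_2,\qquad\kappa_1:=\psi\left(\frac tS\right)\int_\fM e\bigl(\theta(kt+s_1-s_2)\bigr)\,d\theta,
$$
and with $\kappa_2$ defined in the same way from $\fm$, put
$$
\cE_i:=\sum_{(s_1,s_2)=1}\lambda^{(1)}_{s_1}\lambda^{(2)}_{s_2}\sum_{m_1,n_1,m_2,n_2}\alpha_{m_1}\beta_{n_1}\alpha'_{m_2}\beta'_{n_2}\,\kappa_i(t,s_1,s_2).
$$
Note that $\kappa_1+\kappa_2$ is the indicator of $kt=s_2-s_1$.

\begin{proposition}[Reduction to a determinant equation]\label{prop:disp}
If $\cE_1,\cE_2\ll XSL^{1/2-r/8}$ for all such data, then Theorem~\ref{thm:II} holds.
\end{proposition}
\begin{proof}
Put $A_1=\lceil A\rceil+4$ and $r_0=9A_1+4$. Split $\lambda$ into $O(\log L)$ pieces according to the number of prime factors of $s$ and the dyadic range of the largest. It suffices to obtain $O(XSL^{3-A_1})$ for each piece. Expand the square and put $g=(s_1,s_2)$. By \eqref{eq:shiu} each pair $s_1,s_2$ contributes $O(XL^3/S)$. So the $O(S^2L^{-A_1})$ pairs with $g>L^{A_1}$ are acceptable.

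Fix $g\le L^{A_1}$. It has at most $A_1$ prime factors and does not contain the large prime of $s_1$ or $s_2$. Replace $s_i,S,q$ by $s_i/g,S/g,qg$. Then \eqref{eq:sizes} holds with some $r\ge8A_1+4$, unless the sum is empty. The new $q$ must be divisible by $g$, which means that $km_1n_1\equiv1\pmod g$. We detect this by averaging over characters modulo $g$, which only twists $\alpha_{m_1}$ and $\beta_{n_1}$.

As $s_1,s_2$ are now coprime, the equations $km_in_i=qs_i+1$ have a common solution $q$ exactly when $kt=s_2-s_1$. Finally $p_1\ne p_2$, and $\one_{p_1\ne p_2}$ is four times the average of $\one_{p_1\in\cP_1}\one_{p_2\in\cP_2}$ over all partitions of the primes $p\sim P$ into $\cP_1,\cP_2$. Hence $g$ contributes four times an average of sums $\cE_1+\cE_2$, which is $O(XSL^{-A_1}/g)$. Sum over $g$.
\end{proof}

\section{The first sum}\label{sec:E1}
\begin{lemma}\label{lem:E1}
We have $\cE_1\ll XS/R$.
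\end{lemma}
\begin{proof}
Fix $\sigma_1,\sigma_2$ and $\theta=b/d+\xi$ with $d\le R$ and $|\xi|\le2R/S$. Since $\Sigma^2P^2|\fM|\ll SR^3$, it suffices to bound the remaining sum by $O(XP^2R^{-4})$. Put $v_1=p_2m_1n_1$ and $v_2=p_1m_2n_2$, so that $t=\sigma_2v_1-\sigma_1v_2$. The factor $e(\theta(s_1-s_2))$ goes into the coefficients of $p_1$ and $p_2$.

The $v_i$ are coprime to $d$. So $e(kbt/d)$ is a combination of products $\chi_1(v_1)\chi_2(v_2)$ of characters modulo $d$, with coefficients of total absolute value at most $R$. It remains to show that
\begin{equation}\label{eq:major}
\sum_{v_1,v_2}G_1(v_1)G_2(v_2)\psi(t/S)e(k\xi t)\ll XP^2R^{-5},
\end{equation}
where $G_1,G_2$ are triple convolutions as in Lemma~\ref{lem:mean}.

Put $\delta=\log(\sigma_2v_1/\sigma_1v_2)$ and $\upsilon=\log(v_2/PX)$, so that $t=\sigma_1PXe^\upsilon(e^\delta-1)$, and insert a fixed smooth cutoff in $\upsilon$ equal to $1$ on $[0,3]$. The weight in \eqref{eq:major} is then supported on $\delta\ll1/X$, $\upsilon\ll1$, and its derivative of order $(i,j)$ in $(\delta,\upsilon)$ is $O((RX)^iR^j)$. Write $\widehat G(\omega)=\sum G(v)v^{i\omega}$. By Fourier inversion the left side of \eqref{eq:major} is
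$$
\ll\frac1X\iint\left(1+\frac{|\omega|}{RX}\right)^{-20}\left(1+\frac{|\omega'|}R\right)^{-2}|\widehat G_1(\omega)\widehat G_2(\omega'-\omega)|\,d\omega\,d\omega'.
$$
The integral of $|\widehat G_i|^2$ over any interval of length $R^2X$ is $O(P^2X^2L^8)$ by the mean value theorem. So $|\omega|>R^2X$ contributes $O(XP^2L^8R^{-19})$. Since $P^{2c_0}\ge R^{17}$, Lemma~\ref{lem:mean} bounds the integral of $|\widehat G_1|^2$ over $|\omega|\le R^2X$ by $O(P^2X^2R^{-14})$. By Cauchy's inequality this range contributes $O(XP^2L^4R^{-6})$. As $R\ge L^5$, we obtain \eqref{eq:major}.
\end{proof}

\section{The second sum}\label{sec:E2}
\begin{proposition}\label{prop:E2}
We have $\cE_2\ll XSL^{1/2-r/8}$.
\end{proposition}
The proof does not use \eqref{eq:cancel}, so by symmetry we may assume $M\le N$. Put
$$
J:=\lfloor L^{1/4}\rfloor,\qquad h:=\lceil L^{1/3}\rceil,\qquad Z:=L^{B(J+2)}.
$$
Then $\log Z=o(h)$ and $Z^h=x^{o(1)}$.

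\subsection{Padding and localization}
Let $\cD_j$ be the set of products of $j$ primes from $(L,\Sigma]$, repetitions allowed, and let $\Xi_j:=\sum_{D\in\cD_j}1/D$. For $j\le J$,
$$
j\,\Xi_j=\sum_{D\in\cD_{j-1}}\frac1D\sum_{L<p\le\Sigma}\frac{v_p(D)+1}p\ll\Xi_{j-1}.
$$
As $r=O(1)$, this gives
\begin{equation}\label{eq:Xi}
\Xi_J\ll J^{-r}\Xi_{J-r}.
\end{equation}
We write $\Xi_{J-r}\cE_2=\sum_{D_0\in\cD_{J-r}}\cE_2/D_0$. To each non-zero term of this multiple sum we attach
$$
D=D_0\sigma_2,\qquad D'=D_0\sigma_1,\qquad\bw=(Dp_2m_1,n_2),\qquad\bw'=(D'p_1m_2,n_1).
$$
Then $D_0=(D,D')$ and $\det(\bw,\bw')=D_0t$. We have $t\ne0$ because $p_1\nmid s_2m_1n_1$, and $|t|\le2S<z_0$. The numbers $(m_1,n_2)$ and $(m_2,n_1)$ divide $t$ and have no prime factor up to $z_0$, so they equal $1$. Hence $\bw$ and $\bw'$ are primitive.

For $j\in\Z$ put $\rho=\exp(j/X)$, $\Delta=\rho N/M$ and
\begin{align*}
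\cW_j&:=\{\bw\in\Z^2\text{ primitive}:w_2\sim N,\ |X\log(w_1/w_2)-j|\le3\},\\
\cC_j&:=\{\bw\in\R^2:|w_2|\le2N,\ |w_1-\rho w_2|\le8\Delta/N\}.
\end{align*}
The parallelogram $\cC_j$ has area $64\Delta$ and contains $\cW_j$. We say that a term \textit{belongs to} $j=\lfloor X\log(w_1/w_2)\rfloor$. Since $|t|\le2S$, we then have $\bw,\bw'\in\cW_j$, and both $DP$ and $D'P$ lie in $[\Delta/5,3\Delta]$. We consider only those $j$ to which some term belongs, so that $P/3\le\Delta\le Z$.

The slopes $w_1/w_2$ of $\cW_j$ lie in an interval of length $O(\Delta/N^2)$. Two points of $\cW_j$ in a sublattice $\Lambda\subset\Z^2$ of index $n$ have slopes at least $n/(4N^2)$ apart. Therefore
\begin{equation}\label{eq:points}
|\cW_j\cap\Lambda|\ll1+\Delta/n.
\end{equation}

\subsection{The degenerate terms}
Call a term belonging to $j$ \textit{degenerate} if $S^{-3/4}\cC_j$ contains a point $(D_0a,b)\ne(0,0)$ with $a,b\in\Z$. Taking determinants with $\bw$ and $\bw'$, and using $\Delta\asymp D_0S$, we see that
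$$
i:=bs_2m_1-an_2\qquad\text{and}\qquad i':=bs_1m_2-an_1
$$
are $O(S^{1/4})$. Thus $b\ne0$, and we may take $0<b\le2NS^{-3/4}$. Also $i\ne0$, because $(s_2m_1,n_2)=1$ and $b<n_2$. Put $l=bm_1$. By \eqref{eq:shiu} the number of possible $(s_2,m_1,n_2,a,b)$ is at most
$$
\sum_{s_2}\ \sum_{0<|i|\ll S^{1/4}}\ \sum_{l\le4XS^{-3/4}}\tau(l)\tau(s_2l-i)\ll XS^{1/2}L^3.
$$
Fix one of them. The value of $t$ determines $n_1$ modulo $n_2$, hence $n_1$ and $s_1m_2$, and this leaves $O(L\Sigma)$ choices for $s_1$. If $kt\ne s_2-s_1$ then $|\kappa_2|\le|\fM|$, so such terms have total weight $O(L\Sigma R^3)$.

If $kt=s_2-s_1$, then $km_1n_1\equiv1\pmod{p_1}$, and so $p_1\mid km_1i'+a$. This number is not zero, since otherwise $m_1$ would divide $a$ and hence $i$. So there are $O(S^{1/4}L\Sigma)$ choices for $s_1$, and $s_1$ determines $t$. Altogether, for each $D_0$, the degenerate part of $\cE_2$ is
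\begin{equation}\label{eq:degenerate}
\ll XS^{1/2}L^4\Sigma(R^3+S^{1/4})\ll XS^{4/5}.
\end{equation}

\subsection{A random model}
For each $j$ choose $(u,v)\in\cW_j$ and a matrix
$$
g=\begin{pmatrix}u&u^*\\v&v^*\end{pmatrix}\in\mathrm{SL}_2(\Z),\qquad1\le u^*\le u.
$$
If $\bw=g\bz\in\cC_j$, then $z_2=uw_2-vw_1\ll Z$ and $z_1=(w_1-u^*z_2)/u\ll Z$. The \textit{type} of $j$ is the triple
$$
\cZ=g^{-1}\cW_j,\qquad\cZ_0=(\Z^2\setminus\{0\})\cap S^{-3/4}g^{-1}\cC_j,\qquad\cD=\{D\in\cD_J:\Delta/5\le DP\le3\Delta\}.
$$
Half-planes cut only $O(n^2)$ subsets from a set of $n$ points. Each of $\cZ,\cZ_0$ is cut from a fixed set of $O(Z^2)$ points by four half-planes. So there are $Z^{O(1)}$ types.

Fix a type, and let $\cC=g^{-1}\cC_j$ for one $j$ of this type. Let $\mathcal Q=\prod_{p\le2P}p^J$, and let $\ell:\Z^2\to\Z/\mathcal Q\Z$ be a surjective linear form. For $n\mid\mathcal Q$ the lattice $\Lambda_n=\{\bz:n\mid\ell(\bz)\}$ has index $n$. Call $n$ \textit{regular} if $\Lambda_n\cap\cZ_0=\emptyset$.

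We define a matrix $\sY$ with rows $(\bz,D,p_2)\in\cZ\times\cD\times\cP_2$ and columns $(\bz',D',p_1)\in\cZ\times\cD\times\cP_1$. Put $D_0=(D,D')$, $\sigma_2=D/D_0$, $\sigma_1=D'/D_0$ and $s_i=p_i\sigma_i$. The entry is zero unless $\bz\in\Lambda_D$, $\bz'\in\Lambda_{D'}$ and $D_0$ is regular. In that case $t=\det(\bz,\bz')/D_0$ is an integer, and the entry is
$$
\frac{\sqrt{\sigma_1\sigma_2}}\Sigma\,\lambda^{(1)}_{s_1}\lambda^{(2)}_{s_2}\,\kappa_2(t,s_1,s_2).
$$
Let $\sX=\sX(\ell)$ be obtained by replacing with zero the rows with $p_2\nmid\ell(\bz)$ and the columns with $p_1\nmid\ell(\bz')$.

\begin{lemma}\label{lem:model}
If $\ell$ is uniformly random, then $(\E\|\sX\|^{2h})^{1/h}\ll LJ^r$.
\end{lemma}
\begin{proof}
Condition on $\ell$ at the primes up to $\Sigma$, which fixes $\sY$. The kernels of $\ell$ modulo the primes $p\sim P$ are independent uniformly random lines, and each contains a given primitive vector with probability $1/(p+1)$. We apply Lemma~\ref{lem:sample} with one block for each $p\in\cP_1\cup\cP_2$, with $n=Z^{O(1)}$ and $d=J^r$.

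Call a non-zero entry \textit{exact} if $kt=s_2-s_1$, that is, if
\begin{equation}\label{eq:exact}
k\det(\bz,\bz')=p_2D-p_1D'.
\end{equation}
For exact entries take $a=b=1$. For the other non-zero entries take $a=\Sigma^{-2}$ and $b=\Sigma^2|\fM|^2\le a$. For zero entries take $a=b=0$. Rows and columns play symmetric roles, so we check (ii) and (iii) for rows only.

Let $D_0$ come from a non-zero entry. By Minkowski's second theorem, the successive minima of $\Lambda_{D_0}$ with respect to $\cC$ have product $\asymp D_0/\Delta\asymp1/S$. By regularity the first exceeds $S^{-3/4}$. So in a reduced basis the points of $\Lambda_{D_0}\cap\cC$ have coordinates
\begin{equation}\label{eq:box}
|i_1|\le I_1,\quad|i_2|\le I_2,\qquad I_1I_2\asymp S,\qquad S^{1/4}\ll I_2\le I_1\ll S^{3/4},
\end{equation}
and, with a suitable orientation, $t=i_1i_2'-i_2i_1'$.

\smallskip\noindent\textit{Condition (i).} For fixed $\sigma_1,\sigma_2$ the matrix is a direct sum over $D_0$. By Parseval's identity in $p_1$ and in $p_2$, each summand has norm at most
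$$
\sup_{\theta\in\fm}\bigl\|\bigl(\psi(t/S)e(k\theta t)\bigr)_{(i_1,i_2),(i_1',i_2')}\bigr\|,
$$
the indices running over the box \eqref{eq:box}. Write $\psi(t/S)=\int\widehat\psi(\xi)e(\xi t/S)\,d\xi$. The range $|\xi|>R$ contributes $O(S/R)$. For $|\xi|\le R$ put $\theta'=\theta+\xi/(kS)$. Dirichlet's theorem gives a reduced fraction with denominator $q_0\le S/R$ within $R/(q_0S)$ of $\theta'$, and $q_0>R$ because $\theta\in\fm$. The matrix $(e(k\theta't))$ is the tensor product of $(e(k\theta'i_1i_2'))$ with its adjoint. Its norm is therefore at most
$$
\sum_{|i|\le2kI_2}\min\left(2I_1+1,\|\theta'i\|_{\R/\Z}^{-1}\right)\ll\left(\frac{I_2}{q_0}+1\right)(I_1+q_0L)\ll\frac{SL}R.
$$
Hence $\|\sY\|\ll\Sigma^2SL/R\ll P$.

\smallskip\noindent\textit{Condition (ii).} Consider the exact entries in a row. There are at most $J^r$ choices of $\sigma_2\mid D$ and at most $\Sigma$ choices of $\sigma_1$. Then $\bz'\in\Lambda_{D_0\sigma_1}$ must satisfy $kt\equiv s_2\pmod{\sigma_1}$, where $s_2$ is a unit modulo $\sigma_1$. So $\bz'$ lies in one coset of a sublattice of index $\sigma_1^2$ in $\Lambda_{D_0}$. Since $\sigma_1^2\le I_2$, there are $O(S/\Sigma^2)$ such points in \eqref{eq:box}, and each determines $p_1$. This gives $O(J^rP)$ exact entries.

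By \eqref{eq:points} the row has $O(\Sigma^2P^2)$ non-zero entries in all. The inexact ones thus contribute $O(\Sigma^4R^6)=O(P)$ to the sum of $b$.

\smallskip\noindent\textit{Condition (iii).} Fix a row and a prime $p_1$, and consider the columns with $p_1\mid\ell(\bz')$. There are at most $\Sigma^2$ relevant values of $D'$, and $O(1)$ points of $\cZ\cap\Lambda_{D'p_1}$ for each, by \eqref{eq:points}. So the inexact entries contribute $O(1)$.

Suppose that $(\bz',D',p_1)$ and $(\bz'',D'',p_1)$ both give exact entries. Modulo $p_1$ the vectors $\bz',\bz''$ lie on one line, and by \eqref{eq:exact} they have the same non-zero determinant with $\bz$. Hence $\bz'\equiv\bz''\pmod{p_1}$. Put $\sigma=D/(D,D'')\le\Sigma$. Then $\sigma(\bz'-\bz'')/p_1$ lies in $\Lambda_{(D,D')}$ and in $(2\Sigma/P)\cC\subset S^{-3/4}\cC$. By regularity $\bz'=\bz''$, and then \eqref{eq:exact} gives $D'=D''$. So there is at most one exact entry.

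Lemma~\ref{lem:sample} now gives the result, since $h^2\le L$.
\end{proof}

\subsection{Return to the integers}
Put $U=3ZM$, and let $\ell(\bz)=uz_1+u^*z_2$, where $(u,u^*)$ runs over the coprime pairs in $[1,U]^2$. By M\"obius inversion, each primitive residue class modulo $n$ contains
$$
\frac{U^2}{n^2}\prod_{p\nmid n}\left(1-p^{-2}\right)+O(U\log U)
$$
such pairs. An entry of $\sX(\ell)$ depends only on $\ell$ modulo $Dp_2$ and $D'p_1$. So $\tr(\sX\sX^*)^h$ is a sum of $Z^{O(h)}$ functions of $\ell$, each $1$-bounded and each with a period of size $Z^{O(h)}$ dividing $\mathcal Q$. Since $Z^h=x^{o(1)}$ and $U\ge x^{1/20}$, its average over the pairs differs from its expectation in the model by $O(1)$.

By Lemma~\ref{lem:model} this average is at most $Z^{O(1)}(CLJ^r)^h$ for a constant $C$. Apply Markov's inequality and sum over the types. Apart from $Z^{O(1)}e^{-h}M^2$ exceptional pairs $(u,u^*)$, we get
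\begin{equation}\label{eq:norm}
\|\sX(\ell)\|^2\le eCLJ^r\qquad\text{for every type}.
\end{equation}

The first row $(u,u^*)$ of the matrix $g$ attached to $j$ satisfies $M\le u\le U$. It determines $v$ modulo $u$, and $(u,v)$ determines $j$ up to $O(1)$. So each pair comes from $O(N/M)$ values of $j$, and only $Z^{O(1)}e^{-h}X$ values of $j$ are exceptional. Each of them contributes $Z^{O(1)}$ to $\Xi_{J-r}\cE_2$. As $\Xi_{J-r}\ge1/Z$, their total contribution to $\cE_2$ is $O(X)$.

For the other $j$, note that $\ell(\bz)$ is the first coordinate of $g\bz$, and that $1/D_0=\sqrt{\sigma_1\sigma_2/DD'}$. The non-degenerate terms belonging to $j$ therefore sum to $\Sigma\,f_j^{\top}\sX(\ell)f_j'$. Here the entries of $f_j$ and $f_j'$ are $\alpha_{m_1}\beta'_{n_2}D^{-1/2}$ and $\alpha'_{m_2}\beta_{n_1}D'^{-1/2}$, and $f_j$ is restricted by $\lfloor X\log(w_1/w_2)\rfloor=j$. A vector lies in at most seven sets $\cW_j$, so
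$$
\sum_j\left(\|f_j\|_2^2+\|f_j'\|_2^2\right)\ll\Xi_JPX.
$$
By \eqref{eq:Xi}, \eqref{eq:degenerate} and \eqref{eq:norm},
$$
\cE_2\ll XS^{4/5}+\Sigma(LJ^r)^{1/2}J^{-r}PX\ll XSL^{1/2-r/8}.
$$
This proves Proposition~\ref{prop:E2}.

\section{Proof of Theorem \ref{thm:II} and Corollary \ref{cor:primes}}\label{sec:II}
Theorem~\ref{thm:II} follows from Proposition~\ref{prop:disp}, Lemma~\ref{lem:E1} and Proposition~\ref{prop:E2}, since $R\ge L^r$.

\begin{proof}[Proof of Corollary~\ref{cor:primes}]
Let $F=\vartheta-\nu_{z_0}$. The sum to be estimated is $\langle F,F\rangle$, where $\langle\cdot,\cdot\rangle$ is the positive semidefinite Hermitian form
$$
\langle G,G'\rangle:=\sum_{s_1,s_2}\lambda_{s_1}\overline{\lambda_{s_2}}\sum_{q\le x/S}G\left(\frac{qs_1+1}k\right)\overline{G'\left(\frac{qs_2+1}k\right)}.
$$
Trivially $\langle G,G\rangle\le4S^2\sum_{u\le3x}|G(u)|^2$.

Put $U=x^{1/20}$ and $\varrho=\one_{P^->z_0}$. Vaughan's identity for the von Mangoldt function reads
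$$
\Lambda=\Lambda_{\le U}+\Lambda^\flat+\mu_{>U}*\Lambda_{>U}*1,\qquad\Lambda^\flat:=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1.
$$
The fundamental lemma gives weights $\xi_d\in\{0,\pm1\}$ of level $U$ such that $1*\xi=\varrho$ at all but $x\exp(-cL^{1/2})$ integers up to $3x$, for some $c>0$. Write $F=F_1+F_2+F_3$, where
$$
F_1=\bigl(\Lambda^\flat-\Pi(z_0)^{-1}\bigr)(1*\xi),\qquad F_2=(\varrho\mu_{>U})*\bigl(\varrho(\Lambda_{>U}*1)\bigr).
$$
On $[1,3x]$ the function $F_3$ is $O(L\tau^2)$ and is supported on $O(x\exp(-cL^{1/2}))$ integers. So $\langle F_3,F_3\rangle\ll x$. The function $F_2/(2L)$ splits into $O(L^2)$ dyadic pieces, to which Theorem~\ref{thm:II} applies by Lemma~\ref{lem:mu}. So $\langle F_2,F_2\rangle\ll xSL^{-A}$ if $r_1\ge r_0(A+6)$. By Cauchy's inequality it remains to show that $\langle F,F_1\rangle\ll xSL^{-A}$.

By \eqref{eq:shiu} the terms $s_1=s_2$ give $O(xL^5)$, which is acceptable if $r_1\ge A+5$. Fix $s_1\ne s_2$, and write
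$$
F_1(u)=\sum_{d\mid u,\ d\le U^3}(\gamma_d+\gamma_d'\log u),\qquad\gamma_d,\gamma_d'\ll L\tau(d)^2.
$$
For each $d$, the argument $(qs_1+1)/k$ of $F$ runs over at most one residue class modulo $ds_1$. A prime dividing both this class and its modulus divides $qs_1+1$ and $qs_2+1$. It thus divides $s_1-s_2$ and is below $z_0$. So if the class is not reduced, $\nu_{z_0}$ vanishes on it and $\vartheta$ contributes $O(L)$.

On a reduced class modulo $n\le x^{1/5}$, the fundamental lemma shows that $\nu_{z_0}$ sums up to $y\le3x$ to $y/\varphi(n)+O(xn^{-1}L^{-A'})$, for every $A'$. The same holds for $\vartheta$ on average over $n$, by the Bombieri--Vinogradov theorem. We remove $\log u$ by partial summation and $\tau(d)^2$ by Cauchy's inequality. Each pair $s_1\ne s_2$ then contributes $O(xL^{-A'})$ for every $A'$, which suffices.
\end{proof}

\section{Proof of Theorem \ref{thm:model}}\label{sec:model}
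From now on $N$ is the parameter of Theorem~\ref{thm:model}. Fix $k$, put $x=400N^2$, and let
$$
E(n):=(\vartheta-\nu_{z_0})\left(\frac{n+1}k\right).
$$
Thus $E(n)\ll L$ for $n\le x$. The main step is the following.
\begin{proposition}\label{prop:cut}
Uniformly for $1$-bounded $\alpha,\beta$ we have $\sum_{a,b\le N}\alpha_a\beta_bE(ab)=o(N^2)$.
\end{proposition}

\subsection{Blocks and their energy}
All levels $y,y',z$ below have the form $L^B$ with $B\ge1$ independent of $N$, and $N$ is large in terms of $B$. Let $a$ be uniform in $[1,X]$ with $N\le X\le20N$. By the fundamental lemma,
$$
\Prob(\sm(a;z)=n)=(1+o(1))\Pi(z)/n
$$
uniformly for $z$-smooth $n\le N^{1/4}$. By \eqref{eq:rankin}, larger $n$ have total probability $O(L^{-100})$ under this law and under the harmonic law. Since $E\ll L$, we may and do ignore them.

Let $\cR(U)=\{a\le U:P^-(a)>z\}$, with the uniform probability measure. A \textit{block} is a quadruple $\bc=(n_1,n_2,U,V)$, where $n_1,n_2\le N^{1/4}$ are $z$-smooth and $n_1U,n_2V\in[N,20N]$. Let $T(\bc):L^2(\cR(V))\to L^2(\cR(U))$ be the operator with kernel $E(n_1n_2ab)$, and put
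$$
\Phi(\bc):=T(\bc)T(\bc)^*,\qquad\Psi(\bc):=T(\bc)^*T(\bc).
$$
These depend on $n_1,n_2$ only through their product. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, which is the $L^2$-norm of the kernel.

\begin{lemma}\label{lem:box}
With $n=n_1n_2$ we have $\|T(\bc)\|^4\le\|\Phi(\bc)\|_2^2\ll_k(n/\varphi(n))^4$.
\end{lemma}
\begin{proof}
Let $z_1=N^{1/10}$. Then $\vartheta(u)\ll\nu_{z_1}(u)$ for $z_1<u\le2x$, and smaller $u$ are negligible. So are the diagonal entries of $\Phi$. For $a\ne a^*$ put $\Delta=naa^*|a-a^*|$. The linear forms $b$, $nab+1$, $na^*b+1$ have distinct roots modulo each $p\nmid\Delta$, so the upper bound sieve gives $\Phi(a,a^*)\ll_k(\Delta/\varphi(\Delta))^2$.

By H\"older's inequality it remains to bound the mean of $(m/\varphi(m))^{12}\ll\sum_{d\mid m}d^{-1/2}$ for $m=a$, $a^*$ and $|a-a^*|$. Divisors $d>N^{1/4}$ contribute $o(1)$. Each smaller $d$ divides $m$ with probability $O(1/\varphi(d))$, again by the sieve. So the mean is $O(1)$.
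\end{proof}

Let $a,b$ be independent and uniform in $[1,X]$ and $[1,Y]$. Let $a^*$ be a conditionally independent copy of $a$ given $\sm(a;y)$, and $b^*$ one of $b$ given $\sm(b;y')$. Define
$$
\cE(y,y'):=\iint_{[N,20N]^2}\E\bigl[E(ab)E(a^*b)E(ab^*)E(a^*b^*)\bigr]\frac{dX\,dY}{XY}.
$$
The integrand is the mean square of the conditional expectation of $E(ab)E(a^*b)$ given $a$, $a^*$ and $\sm(b;y')$. So $\cE$ is non-negative and non-decreasing in $y'$, and by symmetry in $y$. Lemma~\ref{lem:box} gives $\cE(z,z)\ll_k1$, with a constant independent of $B$.

Let $y\le z$. For a block $\bc$, let $\Phi_0(\bc)$ be the kernel on $\cR(U)^2$ whose value at $(a,a^*)$ is the average of $E(n_1ab)E(n_1a^*b)$ over
$$
b\le n_2V,\qquad\sm(b;y)=\sm(n_2;y).
$$
It is determined by $n_1$, $U$, $\sm(n_2;y)$ and the \textit{length} $n_2V$. Changing the length by a factor $1+O(L^{-10})$ changes it by $o(1)$ pointwise. Define $\Psi_0(\bc)$ symmetrically, and put
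$$
D(n_1,n_2):=\iint_{[N,20N]^2}\left(\|\Phi-\Phi_0\|_2^2+\|\Psi-\Psi_0\|_2^2\right)\left(n_1,n_2,\frac X{n_1},\frac Y{n_2}\right)\frac{dX\,dY}{XY}.
$$
By Pythagoras' theorem for conditional expectations, the mean of $D$ is, up to the approximation of the laws above, $2\cE(z,z)-\cE(z,y)-\cE(y,z)$. Hence
\begin{equation}\label{eq:pyth}
\sum_{n_1,n_2}\frac{\Pi(z)^2}{n_1n_2}D(n_1,n_2)\le3\bigl(\cE(z,z)-\cE(y,y)\bigr).
\end{equation}

\subsection{Choice of a scale}
Suppose that the sum in Proposition~\ref{prop:cut} has absolute value at least $\eta N^2$ for some $\eta>0$ and arbitrarily large $N$. Take $H$ large in terms of $k$ and $\eta$, then $\varepsilon$ small in terms of $H$, then $I$ large in terms of $\varepsilon$.

We define levels $y_i<y_i'<z_i$ for $i\le I$, starting from $y_1=L$. Given $y_i=L^{B_i}$, choose $y_i'=L^{B_i'}$ so that, with probability at least $1-1/H$, a harmonic $y_i'$-smooth number has at least $r_1(14HB_i)$ distinct prime factors above $y_i$. This is possible by Chebyshev's inequality, as their expected number is $\log(B_i'/B_i)+o(1)$. Put $z_i=y_{i+1}=(y_i')^{H^3}$.

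Let $a,b$ be uniform in $[1,N]$. Let $\cD_i$ be the event that the parts of $a$ and $b$ composed of primes in $(y_i',z_i]$ are single primes $p_1$ and $p_2$ with
\begin{equation}\label{eq:ranges}
(y_i')^{H^2}<p_1\le(y_i')^{2H^2},\qquad(y_i')^H<p_2\le(y_i')^{2H}.
\end{equation}
These events have probability $H^{-6}(\log2)^2+o(1)$ and are asymptotically independent. Let $G$ be the conditional expectation of $\alpha_a\beta_bE(ab)$ given $\sm(a;z_I)$ and $\sm(b;z_I)$. Then $|\E G|\ge\eta$, and $\E|G|^2\ll_k1$ by Lemma~\ref{lem:box}. By Bessel's inequality for the centred indicators of the $\cD_i$, we have $|\E[G\mid\cD_i]|\ge\eta/2$ for all but $O_k(H^{12}\eta^{-2})$ indices $i$. Also $\cE(z_i,z_i)-\cE(y_i,y_i)\le\varepsilon$ for all but $O_k(1/\varepsilon)$ indices. Fix an $i$ with both properties, and drop it from the notation.

We now construct a random block. Let $g_1,\dots,g_4$ be half-harmonic $y'$-smooth numbers. Let $p_1,p_2$ be primes in the ranges \eqref{eq:ranges}, with probability proportional to $1/p$. Let $u,u'$ be uniform in $[1,2]$. All these are independent. Put
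$$
\tilde n:=\exp\left(L^{-10}\lfloor L^{10}\log n\rfloor\right),
$$
call $(\tilde n,\sm(n;y))$ the \textit{class} of $n$, and let $\fK$ be the list of the classes of $g_1,\dots,g_4,p_1,p_2$. Given $\fK$, these six variables are still independent. Set $f_1=g_1g_2$, $f_2=g_3g_4$ and
$$
\bc:=(f_1p_1,f_2p_2,U,V),\qquad U:=\frac{Ne^u}{\tilde g_1\tilde g_2\tilde p_1},\qquad V:=\frac{Ne^{u'}}{\tilde g_3\tilde g_4\tilde p_2}.
$$

Up to a factor $1+o(1)$, the law of $(n_1,n_2)=(f_1p_1,f_2p_2)$ is that of the $z$-smooth parts of $a,b$ given $\cD_i$. The mean of $\alpha_a\beta_bE(ab)$ given these parts is $O(\|T(\bc)\|)$, because $n_1U,n_2V\in[N,8N]$. So $\E\|T(\bc)\|\gg\eta$, while $\E\|T(\bc)\|^4\ll_k1$ by Lemma~\ref{lem:box}. Hence
\begin{equation}\label{eq:large}
\Prob(\|T(\bc)\|\ge\eta_1)\ge\eta_1
\end{equation}
for some $\eta_1>0$ which depends only on $k$ and $\eta$.

\subsection{Exchanging prime factors}
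Call an event \textit{likely} if it fails with probability $O(1/H)$, and write $\Phi\approx\Phi'$ for $\|\Phi-\Phi'\|_2=O(1/H)$. Both implied constants are absolute. Markov's inequality, applied to logarithms, shows that
\begin{equation}\label{eq:small}
f_1f_2\le(y')^{H/2},\qquad\sm(f_1f_2;y)\le y^H
\end{equation}
is likely.

\begin{lemma}\label{lem:exchange}
Let $\bc'$ be obtained from $\bc$ by resampling $g_1,\dots,g_4,p_1,p_2$ conditionally on $\fK$, keeping $U$ and $V$. It is likely that $\Phi(\bc')\approx\Phi(\bc)$ and $\Psi(\bc')\approx\Psi(\bc)$.
\end{lemma}
\begin{proof}
We treat $\Phi$; for $\Psi$ interchange the two sides of the block. Resampling preserves the law. So it suffices to consider separately the resampling of $(g_3,g_4,p_2)$, of $(g_2,p_1)$ and of $(g_1,p_1)$. The last two cases are symmetric.

The law of $(n_1,n_2)$ is $O_H(\Pi(z)^2/n_1n_2)$. Given the six variables, the point $(\log n_1U,\log n_2V)$ is uniform on a unit square. So by \eqref{eq:pyth} and Markov's inequality, $\Phi(\bc)\approx\Phi_0(\bc)$ is likely. Resampling $(g_3,g_4,p_2)$ changes $\Phi_0(\bc)$ by $o(1)$, which settles the first case.

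For $(g_2,p_1)$, choose a prime $p^*\sim\tilde g_2\tilde p_1/g_3$ uniformly at random. Under \eqref{eq:small} it lies in $(y',z]$. Put $V^*=Vp_2/p^*$ and consider the blocks
$$
\bc^*:=(g_1g_2p_1,\ g_3g_4p^*,\ U,\ V^*),\qquad\bc^{**}:=(g_1g_3p^*,\ g_2g_4p_1,\ U,\ V^*).
$$
We claim that $\Phi\approx\Phi_0$ is likely at both. Granting this, it is likely that
$$
\Phi(\bc)\approx\Phi_0(\bc)=\Phi_0(\bc^*)\approx\Phi(\bc^*)=\Phi(\bc^{**})\approx\Phi_0(\bc^{**}).
$$
When $(g_2,p_1)$ is resampled we may keep the same $p^*$, since its law involves only their classes. Then $\Phi_0(\bc^{**})$ changes by $o(1)$, and the lemma follows.

To prove the claim, let $\mathcal F$ be the set of pairs with $D(n_1,n_2)>\varepsilon^{1/2}$. For both blocks, $(\log n_1U,\log n_2V^*)$ is again conditionally uniform on a unit square. So it suffices to show that their pairs $(n_1,n_2)$ are likely to avoid $\mathcal F$. Under \eqref{eq:small}, the joint law of $(g_1,\dots,g_4,p_1,p^*)$ is
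$$
\ll\Prob(g_1,\dots,g_4)\,\frac{\log z}{p_1p^*}\,\one_{y'<p_1,p^*\le z}\,\one_{|\log(g_2p_1/g_3p^*)|\le1}.
$$
This majorant is invariant under $(g_2,p_1)\leftrightarrow(g_3,p^*)$, and so is the event $\cG$ of Lemma~\ref{lem:spread} at level $y'$. Put
$$
\varpi(t):=\Prob\bigl(|\log(g_2/g_3)-t|\le1\bigm|f_1,f_2\bigr).
$$
For either block, the probability that \eqref{eq:small} and $\cG$ hold and that the pair lies in $\mathcal F$ is therefore
\begin{equation}\label{eq:badpair}
\ll\log z\cdot\E\Biggl[\one_\cG\sum_{y'<p,p^*\le z}\frac{\one_{\mathcal F}(f_1p,f_2p^*)}{pp^*}\,\varpi\left(\log\frac{p^*}p\right)\Biggr].
\end{equation}
By \eqref{eq:pyth}, the expectation without the factor $\varpi$ is $O_H(\varepsilon^{1/2})$. Next, the sum of $1/p^*$ over a unit interval for $\log p^*$ is $O(1/\log y')$. So by Lemma~\ref{lem:spread} the expectation with $\varpi^2$ in place of $\one_{\mathcal F}\varpi$ is $O_H((\log y')^{-2})$. By Cauchy's inequality \eqref{eq:badpair} is $O_H(\varepsilon^{1/4})$, which proves the claim.
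\end{proof}

\subsection{Proof of Proposition \ref{prop:cut}}
Write the product $n_1n_2$ for $\bc'$ as $ds$, where $d$ is its $y$-smooth part. Then $\fK$ determines $d$, and determines $s$ up to a factor $1+o(1)$.

It is likely that $d\le y^H$ and that $s$ is $r_1(14HB_i)$-admissible. Indeed $s$ is square-free with probability $1-o(1)$, it has enough prime factors by the choice of $y'$, and under \eqref{eq:small} its cofactor $\sigma=s/p_1$ satisfies $\sigma^{C_0}\le(y')^{3HC_0}<p_1$. Under \eqref{eq:small} there are at most $y^{4H}L^{61}$ values of $\fK$. So it is also likely that the value taken by $\fK$ has probability at least $y^{-5H}$.

Combine these facts with \eqref{eq:large} and Lemma~\ref{lem:exchange}. As $H$ is large, we can fix the original variables so that $\|T(\bc)\|\ge\eta_1$ and all these likely events hold for $\bc'$ with conditional probability at least $\eta_1/2$. Let $\mathcal S\subset(S,2S]$ be the set of the resulting $s$. From here on, implied constants may depend on everything except $N$. Given $\fK$, each $s$ comes from $O(1)$ sextuples, each of unconditional probability $O(1/S)$. Hence $|\mathcal S|\gg Sy^{-5H}$.

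Put $\Phi=\Phi(\bc)$ and $\Psi=\Psi(\bc)$. For $s\in\mathcal S$ let $T_s$ be the operator with kernel $E(dsab)$ on $\cR(U)\times\cR(V)$. Then $T_sT_s^*\approx\Phi$ and $T_s^*T_s\approx\Psi$. In particular $\|T_s\|\ge\eta_1/2$. Since $\|T_sT_s^*T_sT_s^*T_s\|=\|T_s\|^5$, we get
$$
\|\Phi T_s\Psi\|_2\ge\|\Phi T_s\Psi\|\ge\tfrac12\|T_s\|^5\gg1.
$$
The kernel of $\Phi T_s\Psi$ is $O(L^5)$, so its $L^1$-norm is $\gg L^{-5}$. Also $|\cR(U)||\cR(V)|\gg x/(dSL)$. Summing over $s$, we find $a_0,b_0$ such that
$$
\sum_{s\in\mathcal S}\Biggl|\sum_{a\in\cR(U)}\sum_{b\in\cR(V)}\Phi(a_0,a)\Psi(b,b_0)E(dsab)\Biggr|\gg xy^{-6H}L^{-6}.
$$
Replace the absolute values by signs $\lambda_s$, and put $q=dab\le x/S$. The coefficient of $q$ is $O(L^4\tau(q))$, so Cauchy's inequality gives
$$
\sum_{q\le x/S}\Biggl|\sum_{s\in\mathcal S}\lambda_sE(qs)\Biggr|^2\gg xSy^{-12H}L^{-23}\ge xSL^{-13HB_i}.
$$
This contradicts Corollary~\ref{cor:primes} with $A=14HB_i$. \qed

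\subsection{Lowering the sieving level}
To finish the proof of Theorem~\ref{thm:model}, put $G(n)=(\nu_{z_0}-\nu_w)((n+1)/k)$. By Cauchy's inequality,
$$
\Biggl|\sum_{a,b\le N}\alpha_a\beta_bG(ab)\Biggr|^2\le N\sum_{a,a^*\le N}\Biggl|\sum_{b\le N}G(ab)G(a^*b)\Biggr|.
$$
The terms $a=a^*$ are negligible. For the others put $\Delta=aa^*|a-a^*|$, and expand the inner sum into four sums. Split $b$ into classes modulo $k\prod_{p\le w}p$, and apply the fundamental lemma to the primes in $(w,z_0]$. Each of the four sums equals
$$
N\mathfrak S\prod_{w<p\le z_0}\left(1+O\left(p^{-2}+p^{-1}\one_{p\mid\Delta}\right)\right)+o(N).
$$
Here $\mathfrak S\ll_k(\Delta/\varphi(\Delta))^2$ comes from the primes up to $w$ and is the same in all four. The inner sum is therefore
$$
\ll_kNw^{-1/2}\prod_{p\mid\Delta}\left(1+p^{-1/2}\right)^{O(1)}+o(N).
$$
The product has bounded mean over $a,a^*$, by H\"older's inequality. So the bilinear sum of $G$ is $O_k(w^{-1/4}N^2)$ for large $N$. Together with Proposition~\ref{prop:cut} this proves Theorem~\ref{thm:model}.

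\section{From the local model to the greatest prime factor}\label{sec:final}
The local obstructions in Theorem~\ref{thm:model} disappear on averaging over $k$. The next lemma measures how quickly.
\begin{lemma}\label{lem:ram}
Let $W\ge1$ and $\varepsilon>0$, and give $\Z/W\Z$ the uniform probability measure. For all functions $\phi,\phi'$ on $\Z/W\Z$,
$$
\sum_{d\mid W}d^{-\varepsilon}\bigl|\E_{a,b}\,\phi(a)\phi'(b)c_d(ab+1)\bigr|\ll_\varepsilon\|\phi\|_{L^2}\|\phi'\|_{L^2}.
$$
\end{lemma}
\begin{proof}
Let $p^j\,\|\,W$. For a character $\chi$ modulo $p^j$ put $\tilde\chi=(1-1/p)^{-1/2}\chi$, and define $\epsilon_p$ by $\tilde\chi_0=(1-1/p)^{1/2}+p^{-1/2}\epsilon_p$. The functions $1$, $\epsilon_p$ and $\tilde\chi$ for $\chi\ne\chi_0$ are orthonormal. For $1\le i\le j$,
$$
c_{p^i}(ab+1)=\sum_{\operatorname{cond}\chi=p^i}\chi(-1)\tilde\chi(a)\tilde\chi(b)+\one_{i=1}\bigl(\tilde\chi_0(a)\tilde\chi_0(b)-1\bigr).
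$$
Expand $c_d(ab+1)$ in the tensor product of these systems, and take absolute values. By Bessel's inequality the sum in the lemma is at most $\|\phi\|_{L^2}\|\phi'\|_{L^2}\prod_{p\mid W}\|M_p\|$, where $M_p$ is the direct sum of an identity matrix and
$$
\begin{pmatrix}1+p^{-1-\varepsilon}&p^{-1/2-\varepsilon}\\p^{-1/2-\varepsilon}&p^{-1-\varepsilon}\end{pmatrix}.
$$
Since $\|M_p\|\le1+2p^{-1-\varepsilon}$, the product is $O_\varepsilon(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix $w\ge K+2$ and put $W=\prod_{p\le w}p^K$. We may assume $X,Y\ge W$, since otherwise both sums in the theorem are $o(N^2)$. By Theorem~\ref{thm:model} the left side is
$$
\sum_{a,b}\alpha_a\beta_b\Theta(ab+1)+O_K(w^{-1/4}N^2),\qquad\Theta(n):=\frac1K\sum_{k\le K}k\nu_w(n/k).
$$
The function $k\nu_w(n/k)$ is the density of $k$ times a random unit modulo $W$. Hence
$$
\Theta=\sum_{d\mid W}\theta_dc_d,\qquad\theta_d=\frac1{K\varphi(d)}\sum_{k\le K}c_d(k).
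$$
Here $\theta_1=1$. For $d>1$ we have $\sum_{k\le K}c_d(k)=-\sum_{l\mid d}\mu(d/l)\,l\{K/l\}$, so
$$
|\theta_d|\le\frac{\tau(d)}{\varphi(d)}\min\left(\frac dK,1\right)\ll_\varepsilon K^{-1+\varepsilon}d^{-\varepsilon/2}.
$$
The term $d=1$ gives the main term. For the others apply Lemma~\ref{lem:ram} to $\phi(v)=(W/X)\sum_{a\equiv v\,(W)}\alpha_a$, which has $\|\phi\|_{L^2}^2\le2\|\alpha\|_2^2/X$, and to the corresponding function for $\beta$. This gives the stated error term, with a constant independent of $w$. Finally let $w$ tend to infinity slowly with $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At least half of the elements of $\cA$ exceed $|\cA|/2$. So for some $i\ge0$, with $X=2^i|\cA|$, the set $\cA'=\cA\cap(X/2,X]$ satisfies
$$
|\cA'|\gg2^{-i/4}|\cA|=2^{-5i/4}X.
$$
Choose $Y=2^j|\cB|$ and $\cB'$ in the same way. Then $X,Y\le2N$ and $2^i,2^j\le2/\delta$.

Apply Theorem~\ref{thm:count}, with $2N$ in place of $N$ and $\varepsilon=1/4$, to the indicators of $\cA'$ and $\cB'$. Its right side is
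$$
|\cA'||\cB'|\left(1+O\left(K^{-3/4}2^{5(i+j)/8}\right)\right)+o(N^2).
$$
Take $K=\lceil C2^{5(i+j)/6}\rceil$ with a large absolute constant $C$. For given $\delta$ there are only finitely many such $K$, and $|\cA'||\cB'|\gg_\delta N^2$. So this expression is positive for $N\ge N_0(\delta)$. Hence $ab+1=kp$ for some $a\in\cA'$, $b\in\cB'$ and $k\le K$, and
$$
p\ge\frac{XY}{4K}\gg2^{(i+j)/6}|\cA||\cB|\ge|\cA||\cB|,
$$
with an absolute implied constant.
\end{proof}

\section*{AI declaration}
This manuscript, including its proofs, was written by Claude (Anthropic).

\end{document}
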